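\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\swapnumbers
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}
\newtheorem{remark}[subsubsection]{Remark}

\newcommand\CC{\mathbb{C}}
\newcommand\PP{\mathbb{P}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\RR{\mathbb{R}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\VV{\mathbb{V}}
\newcommand\LL{\mathbb{L}}
\newcommand\Qbar{\overline{\QQ}}
\newcommand\bG{\mathbf{G}}
\newcommand\bK{\mathbf{K}}
\newcommand\cA{\mathcal{A}}
\newcommand\cB{\mathcal{B}}
\newcommand\cE{\mathcal{E}}
\newcommand\cF{\mathcal{F}}
\newcommand\cH{\mathcal{H}}
\newcommand\cK{\mathcal{K}}
\newcommand\cO{\mathcal{O}}
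\newcommand\cU{\mathcal{U}}
\newcommand\cW{\mathcal{W}}
\newcommand\frg{\mathfrak{g}}
\newcommand\frn{\mathfrak{n}}
\newcommand\so{\mathfrak{so}}
\newcommand\ee{\mathbf{e}}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\PSO}{PSO}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\im}{Im}

\title{Motives on trialitarian Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct infinitely many Shimura varieties of type ${}^3D_4$ that contain a Hodge generic curve on which the canonical variations of Hodge structure are of geometric origin. None of them is of abelian type, and two of them have dimension six. The curves come from rigid $\Spin_8$-local systems whose three representations of dimension eight are Galois conjugate. As a consequence, trialitarian groups of Hermitian type are Mumford--Tate groups of motives over number fields.
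\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
This paper is about the Hodge structures parametrized by Shimura varieties of trialitarian type, and whether they come from algebraic geometry.

\subsection{The goal}
Let $(\bG,X)$ be a Shimura datum with $\bG$ adjoint. A rational representation $V$ of $\bG$ gives a Hodge structure $V_x$ of weight zero for each $x\in X$, and a variation $\VV$ on each Shimura variety $\Sh_{\bK}(\bG,X)$ of neat level. The point $x$ is \emph{Hodge generic} if its Mumford--Tate group is $\bG$. We say that a rational variation of Hodge structure of weight zero on a curve over $\Qbar$ is \emph{of geometric origin} if, on a dense open subset, it is a direct summand of $R^{2d}f_*\QQ(d)$ for some $d$ and some smooth projective morphism $f$ defined over $\Qbar$.

Deligne \cite{D79} expressed the hope that such a Shimura variety parametrizes a family of motives. Milne \cite{Milne} proved this for data of abelian type. Deligne's classification leaves out the types $E_6$ and $E_7$, the mixed types $D_n$, and the \emph{trialitarian} type $D_4$, in which the Galois group permutes the three ends of the Dynkin diagram transitively. The trialitarian case is the first one encountered as the dimension grows: it starts in dimension six, and every adjoint datum of smaller dimension is of abelian type. Its real groups are the familiar groups $\SO(2,6)$, but the Kuga--Satake construction is unavailable, because the spin representations are Galois conjugate to the vector representation.

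As far as we know, no Hodge generic point of any trialitarian Shimura variety was known to come from geometry. Our goal is to prove that such points exist, and that they come in families.

\subsection{Applications}
\subsubsection{Exceptional Mumford--Tate groups}
Serre's question on motives with exceptional Galois groups was answered for $G_2$ by Dettweiler and Reiter \cite{DR10}, and for $E_7$ and $E_8$ by Yun \cite{Yun}. Kr\"amer, Litt and Maculan \cite{KLM} found families with monodromy $E_6$; their introduction surveys the other known constructions. The Hodge structures in these three papers are not of Shimura type. We obtain the exceptional forms ${}^3D_4$, with Hodge structures of Shimura type (Corollary \ref{c:main}).

\subsubsection{Motives of Shimura type that are not abelian}
One special case is a Hodge structure of rank $28$ with Hodge numbers $(6,16,6)$ that occurs in the cohomology of a variety over a number field. Its Mumford--Tate domain is the six-dimensional domain of type IV, yet it cannot be built from abelian varieties by tensor operations.

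\subsection{Main results}
The construction depends on three rational numbers. We identify $(\QQ/\ZZ)/\pm1$ with $\QQ\cap[0,\frac12]$. The group $\Aut(\CC)$ acts on this set through the cyclotomic character.

\begin{defn}\label{d:good}
A subset $u=\{a,b,c\}$ of $(\QQ/\ZZ)/\pm1$ is \emph{good} if
\begin{equation}\label{good}
0<b<\tfrac16<a<\tfrac13<c<\tfrac12,\qquad a+b<c,\qquad b+c\neq\tfrac12 .
\end{equation}
It is \emph{admissible} if $\sigma u$ is good for every $\sigma\in\Aut(\CC)$, and the stabilizer of $u$ acts transitively on $u$. In that case let $K$ be the fixed field of the stabilizer, and put $E=\QQ(\cos2\pi a)$. Then $E/K$ is a cyclic cubic extension of totally real fields.
\end{defn}

Put $Y=\PP^1-\{0,1,\infty\}$.

\begin{theorem}\label{th:main}
Let $u$ be admissible. There is an adjoint group $G$ over $K$ of type ${}^3D_4$, with associated cubic extension $E/K$, and a Shimura datum $(\bG,X)$ with $\bG=\Res_{K/\QQ}G$ and $\dim X=6[K:\QQ]$, having the following property. For every neat level $\bK$ there are a connected finite \'etale cover $C\to Y$ and a morphism $\varphi:C\to\Sh_{\bK}(\bG,X)$ of complex varieties such that
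\begin{enumerate}
\item the image of $\pi_1(C)$ is Zariski dense in $\bG$, and $\varphi(C)$ is Hodge generic;
\item for every rational representation $V$ of $\bG$, the variation $\varphi^*\VV$ is of geometric origin.
\end{enumerate}
\end{theorem}

\begin{cor}\label{c:main}
For these data, $X$ contains a dense set of Hodge generic points $x$ such that $(\Lie\bG)_x$ is a direct summand of $H^{2d}(Z,\QQ(d))$ for some smooth projective variety $Z$ over $\Qbar$. None of these Hodge structures lies in the Tannakian category generated by the cohomology of abelian varieties.
\end{cor}

We do not prove that $\VV$ is of geometric origin on the whole Shimura variety. The construction also does not reach type ${}^6D_4$.

\subsubsection{Examples}
(1) Let $N$ be a positive multiple of $9$, and let $u=\{\frac1N,\frac1N+\frac13,\frac1N-\frac13\}$. Each conjugate of $u$ has the form $\{x,\frac13-x,\frac13+x\}$ with $0<x<\frac16$ and $x\ne\frac1{12}$, so it is good. Multiplication by the unit $1+\frac N3$ modulo $N$ permutes $u$ cyclically. Hence $u$ is admissible, and
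\[
E=\QQ(\cos\tfrac{2\pi}N),\qquad K=\QQ(\cos\tfrac{6\pi}N),\qquad \dim X=\#(\ZZ/N\ZZ)^\times .
\]
This gives infinitely many Shimura data. For $N=9$ we have $K=\QQ$.

(2) The set $\{\frac1{14},\frac3{14},\frac5{14}\}$ is good and is a single Galois orbit. It gives a second datum of dimension six, with $K=\QQ$ and $E=\QQ(\cos\frac{2\pi}7)$.

\subsubsection{The method}
To a good set $u$ we attach a $\Spin_8$-local system on $Y$. It gives three local systems of rank eight, indexed by the elements of $u$. Each is determined by its local monodromy (\S\ref{s:rig}). We construct one of them from an explicit Higgs bundle with Hodge numbers $(1,6,1)$ (\S\ref{s:hodge}), and express it through hypergeometric local systems (\S\ref{s:conv}). Rigidity then identifies all Galois conjugates. This shows both that the Galois group acts by triality and that the Hodge structure is Hermitian at every real place (\S\ref{s:Sh}).

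Several ideas are borrowed. Reading off a Galois action from local data, including a twist by a diagram automorphism, is the rigidity method of inverse Galois theory \cite{MM}. The use of Hodge bundles to construct rigid local systems is due to Simpson \cite{S91}. Bogner and Reiter \cite{BR} combined Katz's convolution \cite{Katz} with tensor operations to treat symplectically rigid local systems. The map $\varphi$ is an analog of the modular embeddings of triangle groups \cite{CW}.

\section{Rigidity in rank eight}\label{s:rig}
In \S\ref{ss:local} we fix the local monodromy. The main result of this section is Proposition \ref{p:rigid}.

\subsection{Local data}\label{ss:local}
Local systems have complex coefficients unless stated otherwise. Let $g_0,g_1$ be counterclockwise loops around $0,1$ that generate $\pi_1(Y)$, chosen so that $g_\infty=g_0g_1$ is a large circle. We use the same letters for their monodromy. Put $\ee(t)=e^{2\pi it}$. An operator has \emph{exponents} $t_1,t_2,\dots$ if its eigenvalues are $\ee(t_1),\ee(t_2),\dots$.

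\begin{defn}
Let $u_1,u_2,u_3\in(\QQ/\ZZ)/\pm1$. A local system on $Y$ has \emph{type} $(u_1;u_2,u_3)$ if it is irreducible and orthogonal of rank eight, and
\begin{itemize}
\item $g_0$ is semisimple with exponents $\pm u_1,\ \pm u_1,\ \pm(u_2+u_3),\ \pm(u_2-u_3)$;
\item $g_1-1$ has rank two and square zero;
\item $g_\infty$ is semisimple with exponents $0,\ 0,\ \frac12,\ \frac12,\ \pm\frac16,\ \pm\frac13$.
\end{itemize}
\end{defn}

\subsection{Uniqueness}
\begin{prop}\label{p:rigid}
If $6u_1\neq0$ in $\QQ/\ZZ$, any two local systems of type $(u_1;u_2,u_3)$ are isomorphic.
\end{prop}
\begin{proof}
Let $W$ be the fiber of such a local system. Write $s=g_\infty$ and $g_1^{-1}=1+n$. Then $n\in\so(W)$, and its image is an isotropic plane. So $n=iJi^*$, where $i:\CC^2\to W$ is a suitable basis of this plane, $i^*$ is its adjoint, $i^*i=0$, and $J=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. Define $2\times2$ matrices of rational functions
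\[
Q(\lambda)=i^*(1-\lambda s^{-1})^{-1}i,\qquad M(\lambda)=1+Q(\lambda)J .
\]
The Taylor coefficients of $Q$ are the Gram matrices $i^*s^{-k}i$. The planes $s^k\im(i)$ span $W$, since their span is stable under $s$ and $n$. Therefore $Q$ determines $(W,s,n)$ up to isometry. Changing $i$ by an element of $\SL_2$ preserves $n$ and conjugates $M$, and every conjugate arises in this way. It thus suffices to determine $M$ up to conjugation by a constant matrix.

We have $g_0-\lambda=(s-\lambda)\bigl(1+(1-\lambda s^{-1})^{-1}iJi^*\bigr)$. Hence
\begin{equation}\label{detM}
\det M(\lambda)=\det(g_0-\lambda)/\det(s-\lambda),
\end{equation}
and for $\lambda^6\ne1$ the kernels of $M(\lambda)$ and $g_0-\lambda$ have the same dimension. In particular $M(\ee(u_1))=0$.

Since $s$ is orthogonal and $i^*i=0$, we have $Q(\lambda^{-1})=-Q(\lambda)^t$ and $Q(0)=Q(\infty)=0$. So under $\lambda\mapsto\lambda^{-1}$ the scalar part of $M$ is even and the traceless part is odd. The poles of $M$ are simple and lie at sixth roots of unity. Put $y=\lambda+\lambda^{-1}$ and $y_1=2\cos2\pi u_1$, and note that $\lambda^3-\lambda^{-3}=(\lambda-\lambda^{-1})(y^2-1)$. These properties force
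\[
M(\lambda)=\frac{y-y_1}{y^2-1}\left((y-d)+\frac{X_0+yX_1}{\lambda-\lambda^{-1}}\right)
\]
for a scalar $d$ and constant traceless matrices $X_0,X_1$. With $y_\pm=2\cos2\pi(u_2\pm u_3)$, equation \eqref{detM} becomes
\[
(y-d)^2(y^2-4)+\det(X_0+yX_1)=(y^2-1)(y-y_+)(y-y_-).
\]
The coefficient of $y^3$ determines $d$. The equation then determines $\det(X_0+yX_1)$, that is, the traces of $X_0^2$, $X_0X_1$ and $X_1^2$. These traces determine the pair $(X_0,X_1)$ up to conjugacy, provided it has no common eigenvector.

Suppose $\xi$ is a common eigenvector, and put $w=iJ\xi$. Then $\xi$ is an eigenvector of every $Q(\lambda)J$, so $(J\xi)^tQ(\lambda)J\xi=0$. This says that $(w,s^kw)=0$ for all $k$. The span of the vectors $s^kw$ is then nonzero, isotropic and $s$-stable. It is also $n$-stable, because $n(w^\perp)\subset\CC w$. This contradicts irreducibility.
\end{proof}

\section{Hodge bundles and triality}\label{s:hodge}
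We recall the Hodge theory we need in \S\ref{ss:vhs}, and construct a local system of type $(a;b,c)$ in \S\ref{ss:cons}. In \S\ref{ss:tri} we compute its global monodromy and its half-spin local systems.

In this section and the next, $u=\{a,b,c\}$ is good. Put $p=c-b$ and $m=\min(b+c,1-b-c)$. From \eqref{good} we get
\begin{equation}\label{ineq}
\tfrac16<a<p<m<\tfrac12,\qquad a<\tfrac13<m,\qquad p+m>\tfrac23 .
\end{equation}
In type $(a;b,c)$ the exponents of $g_0$ are $\pm a,\pm a,\pm p,\pm m$.

\subsection{Complex variations}\label{ss:vhs}
A \emph{complex variation} means a polarizable complex variation of Hodge structure. We write its Hodge decomposition as $\bigoplus_j\cW^j$. All local monodromies below are quasi-unipotent. We use three results.
\begin{enumerate}
\item[(H1)] The Hodge components of a global flat section are flat \cite{Schmid}, \cite[\S1]{D87}.
\item[(H2)] An irreducible local system underlies at most one complex variation, up to a shift of the grading \cite[Proposition 1.13]{D87}.
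\item[(H3)] Let $(\cE=\bigoplus\cE^j,\theta)$ be a stable parabolic Higgs bundle of parabolic degree zero, with $\theta$ logarithmic and of degree $-1$ for the grading. Then it corresponds to an irreducible complex variation with Hodge numbers $\operatorname{rank}\cE^j$. At each puncture the exponents are the parabolic weights, up to an overall sign. The logarithm of the unipotent part of the monodromy has the same Jordan type as the residue of $\theta$ on the associated graded of the parabolic filtration. The correspondence respects duals and tensor products. See \cite{S90}, in particular the table in its synopsis and Theorem 8.
\end{enumerate}

\subsection{The construction}\label{ss:cons}
\begin{prop}\label{p:exist}
There is a local system $\cW_a$ of type $(a;b,c)$. It underlies a complex variation $\cW^1\oplus\cW^0\oplus\cW^{-1}$ with Hodge numbers $(1,6,1)$, for which the quadratic form has degree zero.
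\end{prop}
\begin{proof}
For real $\alpha,\beta$ let $\cO(\alpha,\beta)$ be the parabolic line bundle $\cO(\alpha\cdot0+\beta\cdot\infty)$ on $\PP^1$, with trivial weight at $1$. Its parabolic degree, which we simply call its degree, is $\alpha+\beta$. Let $\cE$ be the sum of eight such bundles, with generators over $\CC^\times$ and weights as follows:
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|c|cccccc|c}
 & e_+ & e_1&e_2&e_3&e_4&e_5&e_6& e_-\\ \hline
\alpha & a & a&p&m&1-m&1-p&1-a&1-a\\
\beta & 0&-\frac16&-\frac13&-\frac12&-\frac12&-\frac23&-\frac56&-1
\end{array}
\]
The three blocks are $\cE^1,\cE^0,\cE^{-1}$, of degrees $a,0,-a$. Define a symmetric form by $\langle e_+,e_-\rangle=\langle e_i,e_{7-i}\rangle=1$, with all other products zero. If $z$ is the coordinate on $\PP^1$, then $z\langle\ ,\ \rangle$ is a perfect pairing $\cE\otimes\cE\to\cO$ of parabolic bundles.

Consider the isotropic vector $v=e_2+e_3+e_4-e_5+e_6$, and set
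\[
\Theta e_+=v,\quad \Theta e_i=-\langle e_i,v\rangle e_-,\quad \Theta e_-=0,\qquad \theta=\Theta\,\frac{dz}{z(z-1)} .
\]
The operator $\Theta$ is skew, of rank two and square zero. It kills $e_6$. Each of its nonzero matrix entries strictly increases $\alpha$, and decreases $\beta$ by less than $1$. So $\theta$ is a parabolic Higgs field whose graded residues vanish at $0$ and $\infty$, and whose residue at $1$ is $\Theta$. By (H3), it remains to prove stability.

We first split three parabolic bundles into lines. A constant vector $\sum c_ie_i$ spans a subbundle $\cO(\alpha,\beta)$, where $\alpha$ and $\beta$ are the least weights among the $e_i$ that occur in it.

(a) The bundle $\cE^0$ is a sum of lines of degrees $\pm(a-\frac16)$, $\pm(p-\frac13)$, $\pm(\frac12-m)$.

(b) The subbundle $v^\perp\subset\cE^0$ has the basis
\[
e_1+e_2,\quad e_2+e_3,\quad e_3-e_4,\quad e_4-e_5,\quad e_6 .
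\]
The lowest indices in these vectors are distinct, and so are the highest. The basis is therefore adapted to the filtrations at both $0$ and $\infty$. So $v^\perp$ is a sum of lines of degrees
\[
a-\tfrac13,\quad p-\tfrac12,\quad m-\tfrac12,\quad \tfrac13-m,\quad \tfrac16-a .
\]
These are all negative by \eqref{ineq}. Their sum is $p-\frac56$, which is also the degree of the line $\langle v\rangle$.

(c) The quotient $v^\perp/\langle v\rangle$ thus has degree zero. It has the basis
\[
e_1+e_2,\quad e_3-e_4,\quad e_2+e_3\equiv-e_4+e_5-e_6,\quad e_6\equiv-e_2-e_3-e_4+e_5 .
\]
Using the better representative at each of $0$ and $\infty$, we get a generically invertible map
\[
\cO(a,-\tfrac13)\oplus\cO(m,-\tfrac12)\oplus\cO(1-m,-\tfrac12)\oplus\cO(1-a,-\tfrac23)\to v^\perp/\langle v\rangle .
\]
Both sides have degree zero, so it is an isomorphism. The four lines have degrees $\pm(\frac13-a)$ and $\pm(\frac12-m)$.

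In a sum of parabolic lines, the degree of a subbundle of rank $r$ is at most the sum of the $r$ largest degrees. Now let $0\ne\cF\subsetneq\cE$ be a $\theta$-stable subbundle. We must show $\deg\cF<0$. Passing to the associated graded for the filtration $\cE^{\le j}$ and saturating does not lower the degree, so we may assume $\cF=\cF^1\oplus\cF^0\oplus\cF^{-1}$. There are four cases.
\begin{itemize}
\item If $\cF^1=\cF^{-1}=0$, then $\cF\subset v^\perp$, and $\deg\cF<0$ by (b).
\item If $\cF^1=0$ and $\cF^{-1}=\cE^{-1}$, then by (a) and \eqref{ineq},
\[
\deg\cF\le-a+(a-\tfrac16)+|p-\tfrac13|+(\tfrac12-m)=\max(p-m,\ \tfrac23-p-m)<0 .
\]
\item If $\cF^1=\cE^1$ and $\cF^{-1}=0$, then $\langle v\rangle\subset\cF^0\subset v^\perp$. By (c),
\[
\deg\cF\le a+(p-\tfrac56)+(\tfrac13-a)+(\tfrac12-m)=p-m<0 .
\]
\item If $\cF^{\pm1}=\cE^{\pm1}$, then $\cF^\perp$ falls under the first case, and $\deg\cF=\deg\cF^\perp<0$. \qedhere
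\end{itemize}
\end{proof}

\subsection{Global monodromy and triality}\label{ss:tri}
\begin{lemma}\label{l:dense}
The monodromy of $\cW_a$ is Zariski dense in $\SO_8$.
\end{lemma}
\begin{proof}
Both $g_0$ and $g_1$ have determinant one. Let $W$ be a fiber, and let $H$ be the Zariski closure of the monodromy. The closed subgroup generated by the conjugates of $g_1$ is connected and normal, and the quotient is generated by the element $g_0$ of finite order. So this subgroup is $H^\circ$, and $H/H^\circ$ is cyclic.

By Clifford theory for a cyclic quotient, $W$ is a sum of $k$ distinct irreducible $H^\circ$-modules, permuted cyclically by $g_0$. If $k>1$, then $k$ is even, and $g_0$ is conjugate to $-g_0$. The simple exponents $\pm p,\pm m$ are then stable under adding $\frac12$. This forces $p+m=\frac12$, contrary to \eqref{ineq}. Hence $H^\circ$ acts irreducibly.

The reductive group $H^\circ$ is the stabilizer of its invariant tensors. By (H1) on a finite cover of $Y$, these form graded subspaces. Hence $\frn=\Lie H^\circ$ is a graded subalgebra of $\so(W)=\so^{1}\oplus\so^0\oplus\so^{-1}$. The line $W^1$ is stable under $\frn^0+\frn^1$, so by irreducibility it generates $W$ under $\frn^{-1}$. Thus $\frn^{-1}W^1=W^0$. Since $\dim\so^{-1}=6$, we get $\frn^{-1}=\so^{-1}$. Likewise $\frn^1=\so^1$, and these two subspaces generate $\so(W)$.
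\end{proof}

\begin{prop}\label{p:tri}
The monodromy of $\cW_a$ has a lift $\widetilde\rho:\pi_1(Y)\to\Spin_8(\CC)$ whose half-spin local systems $\cW_b$ and $\cW_c$ have types $(b;a,c)$ and $(c;a,b)$.
\end{prop}
\begin{proof}
Use the usual coordinates on a Cartan subalgebra of $\so_8$. The vector representation has weights $\pm x_i$. The half-spin representations have weights $\frac12(\pm x_1\pm x_2\pm x_3\pm x_4)$, separated by the parity of the signs. In a suitable basis $g_0$ is the image of $\exp2\pi i(a,a,c+b,c-b)\in\Spin_8$. Take this lift of $g_0$ and the unipotent lift of $g_1$. This defines $\widetilde\rho$, since $\pi_1(Y)$ is free.

By Lemma \ref{l:dense}, $\widetilde\rho$ has Zariski dense image. So both half-spin local systems are irreducible, and they are orthogonal. The exponents of $g_0$ are $\pm b,\pm b,\pm a\pm c$ in one of them, and $\pm c,\pm c,\pm a\pm b$ in the other. The element $g_1$ is a root element. Its class is stable under triality, so its Jordan type is the same in all three representations.

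Finally, $\widetilde\rho(g_\infty)$ is conjugate to $\exp2\pi i(\frac12,\frac13,\frac16,0)$, up to the kernel of $\Spin_8\to\SO_8$. This element has exponents $0,0,\frac12,\frac12,\pm\frac16,\pm\frac13$ in both half-spin representations. The list is stable under adding $\frac12$, so the kernel does not matter.
\end{proof}

Let $\cA_u=\so(\cW_a)$ be the adjoint local system. It is irreducible, and it is a complex variation of Lie algebras with Hodge numbers $(6,16,6)$.

\begin{lemma}\label{l:sep}
Let $u=\{a,b,c\}$ and $u'=\{a',b',c'\}$ be good, and labeled as in \eqref{good}. If $\cA_u\cong\cA_{u'}$ as local systems, then $a=a'$.
\end{lemma}
\begin{proof}
The bracket is, up to a scalar, the only invariant map $\wedge^2\so_8\to\so_8$. So after scaling, the isomorphism respects brackets. It respects the gradings by (H2). Among the three representations of dimension eight, only the vector representation gives the grading element integral eigenvalues. The isomorphism therefore matches the vector representations, and $\cW_{a'}\cong\cW_a\otimes\chi$ for a character $\chi:\pi_1(Y)\to\{\pm1\}$.

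If $\chi(g_0)=-1$, comparing simple exponents gives $p'+m'=1-p-m<\frac13$, contrary to \eqref{ineq}. So $\chi(g_0)=1$, and comparing double exponents gives $a=a'$.
\end{proof}

\section{Convolution and geometric origin}\label{s:conv}
After recalling multiplicative convolution in \S\ref{ss:conv}, we give a formula for $\cW_a$ in Proposition \ref{p:formula} and deduce that it comes from geometry.

\subsection{Multiplicative convolution}\label{ss:conv}
For irreducible local systems $\cF,\cF'$ on $Y$ that are ramified at $1$, let $\cF\star\cF'$ be the local system with fiber
\begin{equation}\label{fiber}
(\cF\star\cF')_z=H^1\bigl(\PP^1,\ j_*(\cF(y)\otimes\cF'(z/y))\bigr),
\end{equation}
where $j$ is the inclusion of $\PP^1-\{0,1,z,\infty\}$. It is the restriction to $Y$ of the middle convolution on $\mathbb{G}_m$ of the two middle extensions. Middle convolution is associative \cite[\S2.6]{Katz}.

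For $\alpha\ne\beta$ in $\QQ/\ZZ$, let $\cK_{\alpha,\beta}$ be the rank one local system with $g_0=\ee(\alpha)$ and $g_\infty=\ee(\beta)$. Formula \eqref{fiber} gives
\[
\cF\star\cK_{\alpha,\beta}=z^\alpha\otimes\mathrm{MC}_{\ee(\beta-\alpha)}(z^{-\beta}\otimes\cF),
\]
where $\mathrm{MC}$ is Katz's additive middle convolution. The results of \cite[Chapters 2, 3 and 6]{Katz} (see \cite{DR00} and \cite[\S2]{BR} for complex coefficients) therefore read as follows. If $\cF\not\cong\cK_{\beta,\alpha}$, then $\cF\star\cK_{\alpha,\beta}$ is irreducible, and convolving it with $\cK_{\beta,\alpha}$ gives back $\cF$. Its monodromy operators $g_i'$ satisfy
\begin{equation}\label{MC}
\begin{aligned}
\bigl(\im(g_0'-\ee(\alpha)),\ g_0'\bigr)&\cong\bigl(\im(g_0-\ee(\beta)),\ g_0\bigr),\\
\bigl(\im(g_1'-1),\ g_1'\bigr)&\cong\bigl(\im(g_1-1),\ \ee(\beta-\alpha)g_1\bigr),\\
\bigl(\im(g_\infty'-\ee(\beta)),\ g_\infty'\bigr)&\cong\bigl(\im(g_\infty-\ee(\alpha)),\ g_\infty\bigr).
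\end{aligned}
\end{equation}
Its rank is the sum of the dimensions of these three spaces, minus the rank of $\cF$.

An irreducible local system on which $g_1$ is a pseudo-reflection is \emph{hypergeometric}. By Levelt's theorem \cite[Theorem 3.5]{BH}, it is determined by its exponents $\alpha_i$ at $0$ and $\beta_i$ at $\infty$. We denote it by $\cH(\alpha;\beta)$. By \eqref{MC}, it is the convolution of the $\cK_{\alpha_i,\beta_i}$.

\subsection{A formula for $\cW_a$}
\begin{prop}\label{p:formula}
There is an isomorphism
\[
\cW_a\cong\Bigl(\wedge^2\cH\bigl(\tfrac1{12}\pm c,\,-\tfrac1{12}\pm b\,;\ \pm\tfrac1{12},\,\pm\tfrac5{12}\bigr)\Bigr)\star\cH\bigl(\pm a\,;\,\pm\tfrac16\bigr).
\]
\end{prop}
\begin{proof}
By \eqref{MC}, $\cW_a\star\cK_{1/6,a}$ has rank $6+2+7-8=7$. Its monodromy is semisimple at $0$ with exponents $-a,-a,\pm p,\pm m,\frac16$, and semisimple at $\infty$ with exponents $0,0,\frac12,\frac12,\pm\frac13,-\frac16$. Convolving again with $\cK_{-1/6,-a}$ gives an irreducible local system $\cU$ of rank $5+2+6-7=6$. Its exponents are
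\[
\pm\tfrac16,\ \pm(c+b),\ \pm(c-b)\ \text{ at }0,\qquad 0,\ 0,\ \tfrac12,\ \tfrac12,\ \pm\tfrac13\ \text{ at }\infty,
\]
and $g_1-1$ has rank two and square zero on $\cU$.

By associativity $\cU=\cW_a\star\cB$, where $\cB=\cH(\pm\frac16;\pm a)$. The local system $\cB$ has rank two and trivial determinant, so it is symplectic. The coefficient system in \eqref{fiber} is then symplectic, and the cup product makes $\cU$ orthogonal. Its monodromy lies in $\SO_6$.

Lift the monodromy to $\Spin_6=\SL_4$, taking for $g_0$ the element $\exp2\pi i(\frac16,c+b,c-b)$ and for $g_1$ the unipotent lift, which is a transvection. Then $\cU=\wedge^2\cH$, where $\cH$ is irreducible of rank four, hence hypergeometric. The exponents of $\cH$ at $0$ are $\frac1{12}\pm c$ and $-\frac1{12}\pm b$. Both possible lifts of $g_\infty$ have exponents $\pm\frac1{12},\pm\frac5{12}$. Undoing the two convolutions gives the formula.
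\end{proof}

\begin{cor}\label{c:geom}
Over a dense open subset $Y'\subset Y$, the local system $\cA_u$ is a direct summand of $R^if_*\CC$ for some $i$ and some smooth projective morphism $f$ defined over $\Qbar$.
\end{cor}
\begin{proof}
Call an irreducible local system \emph{geometric} if it has this property. If $h$ is any morphism to $Y$ defined over $\Qbar$, every irreducible subquotient of $R^kh_!\CC$ over a dense open subset is geometric. This is the standard consequence of resolution of singularities, the weight spectral sequence and Deligne's semisimplicity theorem.

The $\cK_{\alpha,\beta}$ have finite monodromy, so they are geometric. By the K\"unneth formula, the summands of a tensor product of geometric local systems are geometric.

Suppose $\cF$ and $\cF'$ are geometric. On a dense open subset of the $(y,z)$-plane, $\cF(y)\otimes\cF'(z/y)$ is a summand of $R^kg_*\CC$ with $g$ smooth and projective. Moreover $R^kg_*\CC[-k]$ is a summand of $Rg_*\CC$. So $\cF\star\cF'$ is generically a quotient of $R^{k+1}(\mathrm{pr}_z\circ g)_!\CC$, and its constituents are geometric.

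Proposition \ref{p:formula} now shows that $\cW_a$ is geometric. Hence so is $\cA_u=\wedge^2\cW_a$.
\end{proof}

\begin{remark}
The three conjugacy classes have dimensions $22$, $10$ and $24$, with sum $2\dim\SO_8$. So $\cW_a$ is cohomologically rigid as an $\SO_8$-local system. Apart from the field of definition, Corollary \ref{c:geom} is therefore also an instance of the main theorem of F\ae rgeman \cite{Faergeman}, which is based on geometric Hecke operators.
\end{remark}

\section{The Shimura data}\label{s:Sh}
From now on $u$ is admissible. We construct the group in \S\ref{ss:group} and the Hodge structures in \S\ref{ss:datum}. The main results are proved in \S\ref{ss:proof}.

\subsection{The group}\label{ss:group}
Let $\rho:\pi_1(Y)\to\PSO_8(\CC)$ be induced by $\widetilde\rho$, and let $\Gamma$ be its image. For $\sigma\in\Aut(\CC)$, write $\sigma\cF$ for the local system obtained by applying $\sigma$ to the monodromy matrices of $\cF$.

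If $\cF$ has type $(u_1;u_2,u_3)$, then $\sigma\cF$ has type $(\sigma u_1;\sigma u_2,\sigma u_3)$. The set $\sigma u$ is good, so \S\ref{s:hodge} attaches three local systems to it. Proposition \ref{p:rigid} gives
\begin{equation}\label{conj}
\sigma\bigl(\cW_t(u)\bigr)\cong\cW_{\sigma t}(\sigma u)\quad(t\in u),\qquad\text{hence}\qquad\sigma\cA_u\cong\cA_{\sigma u}.
\end{equation}
For the second isomorphism we used that $\cA_u\cong\so(\cW_t)$ for each of the three $t\in u$.

\begin{prop}\label{p:group}
There is a $K$-form $G$ of $\PSO_8$ with $\Gamma\subset G(K)$. The group $\Gamma$ is Zariski dense in $\bG=\Res_{K/\QQ}G$. The absolute Galois group of $K$ acts on the Dynkin diagram of $G$ through a faithful action of $\Gal(E/K)$.
\end{prop}
\begin{proof}
If $\sigma u=u$, then $\sigma\cA_u\cong\cA_u$ by \eqref{conj}. Conversely, if $\sigma\cA_u\cong\cA_u$, then $\sigma u$ meets $u$ by Lemma \ref{l:sep}. Both sets are orbits of the stabilizer of $u$, because the action factors through an abelian group. So $\sigma u=u$. It follows that the traces of $\Ad\Gamma$ generate exactly $K$.

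By Vinberg's theorem \cite{Vinberg}, a Zariski dense subgroup of a complex adjoint semisimple group consists of rational points of a form over the field generated by its adjoint traces. This gives $G$.

The group $\bG_\CC$ is a product of simple groups indexed by the embeddings $\tau$ of $K$, and $\Gamma$ is dense in each factor. If it were not dense in the product, Goursat's lemma would give two factors with isomorphic adjoint representations of $\Gamma$. The two embeddings would then agree on all traces, hence on $K$. This proves density.

For $t\in u$ let $r_t$ be the representation of the simply connected cover of $G_\CC$ such that $r_t\circ\widetilde\rho$ is the monodromy of $\cW_t$. The three $r_t$ correspond to the ends of the Dynkin diagram. Let $\sigma\in\Aut(\CC/K)$, and define $t'$ by $\sigma r_t\sigma^{-1}\cong r_{t'}$. Both $\sigma\widetilde\rho$ and $\widetilde\rho$ lift $\rho$, so they agree on a subgroup of finite index. On that subgroup $\sigma\cW_t\cong\cW_{t'}$, while $\sigma\cW_t\cong\cW_{\sigma t}$ by \eqref{conj}. The subgroup is still Zariski dense in $\Spin_8$, so $t'=\sigma t$. Thus the action on the three ends is the action on $u$.
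\end{proof}

\subsection{The Hodge structures}\label{ss:datum}
Let $\LL$ be the rational local system on $Y$ with fiber $\Lie\bG$. Its complexification is the sum of the distinct conjugates $\cA_{\sigma u}$, each taken once. So $\LL$ is irreducible over $\QQ$, and $\End(\LL)=K$.

\begin{prop}\label{p:datum}
The local system $\LL$ underlies a polarizable rational variation of Hodge structure. Its Hodge structures are given by a $\Gamma$-equivariant holomorphic map from the universal cover of $Y$ to a component $X^+$ of a Shimura datum $(\bG,X)$, and $\dim X=6[K:\QQ]$.
\end{prop}
\begin{proof}
Fix $\tau:K\to\RR$, and let $\frg_\tau=\LL\otimes_{K,\tau}\RR$. By \eqref{conj}, its complexification is isomorphic, as a local system of Lie algebras, to $\cA_{u'}$ for a good set $u'$. It is therefore a complex variation $\frg^1\oplus\frg^0\oplus\frg^{-1}$ of Lie algebras, with Hodge numbers $(6,16,6)$.

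The subbundles $\overline{\frg^{-j}}$ define a second complex variation, with the same range of indices. By (H2), $\overline{\frg^{-j}}=\frg^j$. Hence $\frg_\tau$ is a real variation of types $(1,-1),(0,0),(-1,1)$. At each point the Hodge structure respects the bracket, so it is given by a nontrivial homomorphism $h_\tau$ from the Deligne torus to $G\otimes_{K,\tau}\RR$.

Let $B$ be the Killing form. By irreducibility, the polarization is a real multiple of the flat Hermitian form $B(x,\overline{x'})$. So $B(x,\Ad h_\tau(i)\,\overline x)$ is definite. It is negative on the Lie algebra of the image of $h_\tau$, which is a compact torus. Therefore $\Ad h_\tau(i)$ is a Cartan involution.

It follows that $h=(h_\tau)_\tau$ satisfies the axioms of a Shimura datum \cite[2.1.1]{D79}. On the universal cover of $Y$ the homomorphisms $h$ vary continuously, so they lie in one component $X^+$ of one conjugacy class $X$. The resulting map is equivariant, and it is holomorphic because the Hodge filtration is. Each $\tau$ contributes $\dim\frg^{-1}=6$ to $\dim X$.
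\end{proof}

\begin{lemma}\label{l:Q}
The variation $\LL$ contains a local system of lattices, and it is of geometric origin.
\end{lemma}
\begin{proof}
Take $f$, $i$ and $Y'$ as in Corollary \ref{c:geom}. We may assume $f$ has pure relative dimension $d$. Put $\mathbb{H}=R^if_*\QQ$. The space $P=\Hom_{\pi_1(Y')}(\LL,\mathbb{H})$ is nonzero, since its complexification is. So $\LL$ embeds in $\mathbb{H}$ as a local system on $Y'$. As $\pi_1(Y')\to\pi_1(Y)$ is onto, $\Gamma$ preserves a lattice.

By (H1), $P$ is a Hodge structure. The field $K$ acts on $P$ and on $\LL$ by Hodge endomorphisms, and evaluation is an injective morphism of variations $P\otimes_K\LL\to\mathbb{H}$. The map $x\mapsto1\otimes\mathrm{ad}(x)$ embeds $\LL$, as a variation, in the variation of $\QQ$-linear endomorphisms of $P\otimes_K\LL$. Polarizable variations form a semisimple category. So $\LL$ is a summand of $\mathbb{H}^\vee\otimes\mathbb{H}$. By Poincar\'e duality and the K\"unneth formula, this is a summand of $R^{2d}(f\times_{Y'}f)_*\QQ(d)$.
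\end{proof}

\subsection{Proofs of the main results}\label{ss:proof}
\begin{proof}[Proof of Theorem \ref{th:main}]
Take $G$ and $X$ from Propositions \ref{p:group} and \ref{p:datum}. By Lemma \ref{l:Q}, $\Gamma$ lies in a compact open subgroup of the finite adelic points of $\bG$. So $\Gamma\cap\bK$ has finite index in $\Gamma$. Let $C\to Y$ be the corresponding cover; it is defined over $\Qbar$.

The map of Proposition \ref{p:datum} descends to a holomorphic map $\varphi:C\to\Sh_{\bK}(\bG,X)$, which is algebraic by Borel's theorem \cite{Borel}. The image of $\pi_1(C)$ is Zariski dense by Proposition \ref{p:group}. The generic Mumford--Tate group contains the connected monodromy group \cite{Andre}, so it equals $\bG$. This proves (1).

For the adjoint representation, (2) is Lemma \ref{l:Q}. This representation is faithful and self-dual, so every $V$ is a summand of a sum of its tensor powers. Geometric origin is preserved by tensor products, using fiber products. It is preserved by direct sums, using disjoint unions after multiplying by projective spaces to equalize $d$. This proves (2).
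\end{proof}

\begin{proof}[Proof of Corollary \ref{c:main}]
Baldi, Binyamini and Urbanik proved that, for a family defined over $\Qbar$, the Hodge generic $\Qbar$-points are dense in the base \cite[Theorem 1.3]{BBU}. Apply this to the family in Lemma \ref{l:Q}. We get a Hodge generic $x\in X$ such that $(\Lie\bG)_x$ is a summand of $H^{2d}(Z,\QQ(d))$, with $Z$ defined over $\Qbar$. All points of $\bG(\QQ)x$ give isomorphic Hodge structures, and this orbit is dense by real approximation.

Suppose $(\Lie\bG)_x$ lies in the Tannakian category generated by $H^1(A,\QQ)$ for an abelian variety $A$. Then $\Lie\bG$ is a direct factor of the Mumford--Tate Lie algebra of $A$, compatibly with the Hodge cocharacters. Consider the pairs consisting of a simple factor of $\Lie\bG_\CC$ and a nontrivial irreducible representation of that factor occurring in $H^1(A,\CC)$. They form a nonempty Galois stable set.

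The Hodge grading is nontrivial on every simple factor, and $H^1(A)$ has only two Hodge types. So the grading element of the factor has just two eigenvalues, differing by $1$, in each such representation. For a representation of highest weight $(\lambda_1,\dots,\lambda_4)$ its extreme eigenvalues are $\pm\lambda_1$. Hence $\lambda_1=\frac12$, and only half-spin representations occur. But by Proposition \ref{p:group}, the Galois group permutes the eight-dimensional representations of all the factors transitively. So a vector representation occurs as well, which is a contradiction.
\end{proof}

\end{document}
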